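# Geometric endoscopic transfer for unitary groups

Claude

*Autonomous unpublished manuscript*

In [1], Laumon derives a cohomological fundamental lemma for unitary groups, conjectured by Kottwitz, from the purity conjecture of Goresky, Kottwitz and MacPherson [2]. Laumon and Ngô [3], and then Ngô [4] for all groups, proved the fundamental lemma by a global comparison that avoids this conjecture. See also [8] for small characteristic and [9] for finite covers of compactified Jacobians.

The fundamental lemma concerns one test function, whereas the trace formula requires the transfer of all of them. Transfer is known as an identity between numbers, over $p$-adic fields [5], [6] and in large characteristic [7]. Sheaves representing test functions of positive depth are now available [10], [11], but we know of no cohomological transfer theorem for general test sheaves.

In this note we prove such a theorem for unramified unitary Lie algebras, for every constructible test sheaf and in every positive characteristic. For a pure test sheaf, the transfer is given geometrically by the constant term. For an arbitrary sheaf this is false. We show instead that the twisted cohomology is invariant under translation by small central elements of the endoscopic Lie algebra, and we deduce a transfer functor compatible with the unitary Frobenius. The constant sheaf gives an isomorphism of the form studied in [1]; what is new is the treatment of arbitrary coefficients. We do not treat ramified endoscopy or groups outside type A, and we do not claim that our isomorphisms are canonical.

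The translation is the deformation introduced in [1]. We combine it with the purity of the Hitchin fibration, as in [3], using the model attached to a cyclic étale cover (cf. [4], [13]). As Laumon and Rapoport [12] showed for the unit function, the point count becomes accessible once the cover splits. A weight argument in the spirit of [14] shows that this is enough. We use neither the purity conjecture, nor Ngô's support theorem, nor the fundamental lemma.

## 1. Geometric transfer

Let $k$ be an algebraic closure of $\mathbb F_q$, let $F=k((t))$ and $\mathcal O=k[[t]]$, and let $\ell\nmid q$ be a prime. Complexes are bounded constructible $\overline{\mathbb Q}_\ell$-complexes, and functors are derived. A complex over $k$ is *pure* if it comes from a pure complex over a finite subfield.

Fix $n=n_1+\dots+n_b$ and pairwise distinct roots of unity $\kappa_1,\dots,\kappa_b\in\overline{\mathbb Q}_\ell$. Put $M=\prod \mathrm{GL}_{n_i}$, with Lie algebra $\mathfrak m$. Let $\gamma=(\gamma_i)\in\mathfrak m(\mathcal O)$ have characteristic polynomials $P_i$. We call $\gamma$ *regular* if $P=\prod P_i$ is separable. In that case put
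$$R=\mathcal O[x]/(P)\subset E=\prod_iE_i,\qquad E_i=F[x]/(P_i),\qquad r(\gamma)=\sum_{i<j}\operatorname{val}\operatorname{Res}(P_i,P_j).$$

The affine Springer fiber $X_\gamma$ is the reduced scheme of $R$-stable lattices $L\subset E$. Let $\Lambda\subset E^\times$ be generated by one uniformizer in each field factor of $E$. It acts freely, and $Z_\gamma=X_\gamma/\Lambda$ is connected and projective [15], [16]. The character
$$\kappa(\lambda)=\prod_i\kappa_i^{\operatorname{val}\det(\lambda|E_i)}$$
defines a rank one local system $\mathcal L_\kappa$ on $Z_\gamma$.

Fix a level $N\ge0$. Regard $\mathfrak g_N=\mathfrak{gl}_n(\mathcal O/t^N)$ and $G_N=\mathrm{GL}_n(\mathcal O/t^N)$ as $k$-varieties, and put
$$\mathcal G=[\mathfrak g_N/(G_N/\mathbb G_m)].$$
Define $\mathcal P$ and $\mathcal M$ in the same way with block triangular and block diagonal matrices. For $N=0$ these three stacks are, by convention, a point. A *test sheaf* is a complex on $\mathcal G$.

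Reducing a lattice and its operator $x$ modulo $t^N$ gives morphisms
$$\varepsilon:Z_\gamma\to\mathcal G,\qquad \varepsilon_M:\prod_iZ_{\gamma_i}\to\mathcal M .$$
With $r=r(\gamma)$, set
$$K_\gamma=\varepsilon_!\mathcal L_\kappa[2r](r),$$
$$H^\kappa(\gamma,\mathcal F)=R\Gamma(Z_\gamma,\mathcal L_\kappa\otimes\varepsilon^*\mathcal F)[2r](r)=R\Gamma_c(\mathcal G,K_\gamma\otimes\mathcal F).$$

The constant term $\mathrm{CT}\,\mathcal F$ is obtained by $*$-pullback to $\mathcal P$ and $!$-pushforward to $\mathcal M$. Its stalk at $y$ is $R\Gamma_c(y+\mathfrak n_N,\mathcal F)[2d](d)$, where $\mathfrak n_N$ consists of the strictly block upper triangular matrices and $d=\dim\mathfrak n_N$.

**Theorem 1.1.** *For every pure test sheaf $\mathcal F$ and every regular $\gamma$,*
$$H^\bullet(Z_\gamma,\mathcal L_\kappa\otimes\varepsilon^*\mathcal F)\;\cong\;H^{\bullet-2r}\Big(\prod_iZ_{\gamma_i},\ \varepsilon_M^*\,\mathrm{CT}\,\mathcal F\Big)(-r).$$
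*If $\gamma$ is defined over a finite field, a suitable power of Frobenius has the same eigenvalues on the two sides, in each degree.*

This applies to intersection complexes of orbits and to their Fourier transforms. It also applies to the cohomology of $\Lambda\backslash\{g\in \mathrm{GL}_n(F)/I: g^{-1}\gamma g\in\mathfrak l\}$, for any parahoric $I\subset\mathrm{GL}_n(\mathcal O)$ and any $I$-stable lattice $\mathfrak l\subset\mathfrak{gl}_n(\mathcal O)$.

The *unitary case* is the case $b=2$, $(\kappa_1,\kappa_2)=(1,-1)$, $P_i\in\mathbb F_q[[t]][x]$. We then choose the set of uniformizers stable under the Frobenius $\mathrm{Fr}$. The *unitary Frobenius* $\sigma$ is the composite of $\mathrm{Fr}$ with $L\mapsto(R:L)$ on $Z_\gamma$, and with transposition on $\mathcal G$. Since $(R:L)\cong\operatorname{Hom}_{\mathcal O}(L,\mathcal O)$, the morphism $\varepsilon$ commutes with $\sigma$. We give $\mathcal L_\kappa$ the $\sigma$-structure that is trivial at the point $R$.

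**Theorem 1.2.** *Let $z=(z_i)\in(t^N\mathcal O)^b$, viewed in the center of $\mathfrak m(\mathcal O)$. If $\gamma$ and $\gamma+z$ are regular, then*
$$K_\gamma\cong K_{\gamma+z}.$$
*Hence $H^\kappa(\gamma,\mathcal F)\cong H^\kappa(\gamma+z,\mathcal F)$, functorially in the test sheaf $\mathcal F$. In the unitary case, with $z_i\in\mathbb F_q[[t]]$, the isomorphism can be chosen to commute with $\sigma$.*

To state the transfer, take $b=2$ and put $c=n_1n_2(N+n_1n_2)$. Let $\mathrm p$ be the projector of $F^n$ onto $F^{n_1}$, and let $Y$ be the ind-scheme of lattices $L\subset F^n$ with $t^c\mathrm pL\subset L$. The $M(F)$-orbit of $L$ is determined by the isomorphism class of $\mathrm pL/(L\cap F^{n_1})$. So $M(F)$ has finitely many orbits on $Y$, and the stabilizers are open and bounded.

A *test sheaf for $M$* will mean an $M(F)$-equivariant complex $\mathcal H$ on $Y\times\mathfrak m(F)$ whose restriction to each $\{L\}\times\mathfrak m(F)$ is supported on a lattice and is pulled back from the quotient by a smaller lattice. Its stable orbital cohomology is
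$$H^{\rm st}(\gamma,\mathcal H)=R\Gamma_c(Y/\Lambda,\mathcal H|_{Y\times\{\gamma\}}).$$
If $\mathcal H$ is supported on the orbit of $\mathcal O^n$ and comes from $\mathcal M$, this is $R\Gamma(Z_{\gamma_1}\times Z_{\gamma_2},\varepsilon_M^*\mathcal H)$. We let $\sigma$ act by $(L,\gamma)\mapsto(\mathrm{Fr}(L)^\vee,{}^t\mathrm{Fr}(\gamma))$.

**Theorem 1.3** (geometric transfer). *There is an explicit exact functor $\mathcal F\mapsto\mathcal F^H$ from test sheaves to test sheaves for $M$ such that*
$$H^\kappa(\gamma,\mathcal F)\cong H^{\rm st}(\gamma,\mathcal F^H)$$
*for every regular $\gamma$, functorially in $\mathcal F$. For $\kappa=(1,-1)$, a $\sigma$-structure on $\mathcal F$ induces one on $\mathcal F^H$, and the isomorphism commutes with $\sigma$ when $\gamma$ is Hermitian, that is, fixed by $\sigma$.*

The trace of $\sigma$ on the left is $(-q)^{-r}$ times the $\kappa$-orbital integral of the trace function of $\mathcal F$ (cf. [2], §15). The trace on the right is a finite sum, over the orbits in $Y$, of stable orbital integrals for $U(n_1)\times U(n_2)$ and its pure inner forms.

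*Remark 1.4.* Purity cannot be dropped from Theorem 1.1. Take $n=N=2$, $\gamma=(0,t)$ and $\kappa=(1,-1)$, so that $Z_\gamma$ is a nodal cubic. Let $S$ consist of the $y_0+ty_1$ such that $y_0$ is nilpotent, $\operatorname{tr}y_1=1$, $\operatorname{tr}(y_0y_1)=0$, and $y_1$ has distinct eigenvalues if $y_0=0$. Choosing a line stable under $y_0$ and $y_1$ defines a finite map $\widetilde S\to S$, with two-point fibers where $y_0=0$ and one-point fibers elsewhere. In the direct image of the constant sheaf, take the subsheaf of sections whose two values have sum zero where $y_0=0$, and let $\mathcal F$ be its extension by zero. Then $\varepsilon^*\mathcal F\cong\mathcal L_\kappa$, while $\mathcal F$ is constant on $\gamma+\mathfrak n_2$. The two sides of Theorem 1.1 have total dimensions $3$ and $1$.

## 2. Globalization and translation

In Sections 2 to 4 we assume that the $\kappa_i$ run through all $e$-th roots of unity, that all $n_i$ equal one integer $n'$, and that $q$ is large enough. Section 5 reduces the theorems to this situation.

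Choose an elliptic curve $B'$ over $\mathbb F_q$ with a rational point of order $e$. For $e=2$ this is possible for every $q$: take $y^2=x^3-x$ in odd characteristic and $y^2+xy=x^3+1$ in characteristic $2$. In general, take an ordinary curve and enlarge $q$. The quotient by this point is a cyclic étale cover $\rho:B'\to B$ of degree $e$.

Let $\mathcal E$ be the summand of $\rho_*\overline{\mathbb Q}_\ell$ given by a faithful character. Each geometric point $v'$ above $v\in B$ gives a basis vector $u_{v'}$ of $\mathcal E_v$, and these vectors differ by the $e$-th roots of unity. The origin $o\in B$ has $e$ rational preimages $o_i$. We number them so that $\kappa_iu_{o_i}$ is independent of $i$. Geometric class field theory gives a rank one character sheaf $\widetilde{\mathcal E}$ on $\operatorname{Pic}(B)$ with stalk $\bigotimes\mathcal E_v^{\otimes m_v}$ at $\mathcal O(\sum m_vv)$.

Fix a rational point $\infty\ne o$, a line bundle $D$ on $B$ with $\deg D\ge N+6$, a uniformizer $t$ at $o$, and a trivialization of $D$ near $o$.

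A point $a\in\bigoplus_{j=1}^nH^0(B,D^j)$ is a monic polynomial and defines a spectral curve $\pi:C\to B$. Let $\mathcal A$ be the open set where $C$ is geometrically integral and étale over $\infty$. The relative compactified Jacobian of degree zero, $f:\overline J\to\mathcal A$, is proper [17]. There are morphisms
$$\mathrm{ev}:\overline J\to\mathcal G,\quad \mathcal N\mapsto(\pi_*\mathcal N,x)|_{No},$$
$$\delta:\overline J\to\operatorname{Pic}^0(B),\quad\mathcal N\mapsto\det\pi_*\mathcal N\otimes(\det\pi_*\mathcal O_C)^{-1}.$$
Put $\mathcal L=\delta^*\widetilde{\mathcal E}$, and consider the complex
$$\mathbf K=(f,\mathrm{ev})_!\mathcal L\quad\text{on }\mathcal A\times\mathcal G.$$

The involution $\mathcal N\mapsto\mathcal Hom(\mathcal N,\mathcal O_C)$ replaces $\pi_*\mathcal N$ by $(\pi_*\mathcal N)^\vee\otimes D^{1-n}$. It therefore transposes $\mathrm{ev}$ and inverts $\delta$. In the unitary case, its composite with $\mathrm{Fr}$ is again called $\sigma$. As $\widetilde{\mathcal E}$ has order two, $\mathcal L$ has a $\sigma$-structure trivial along the section $\mathcal O_C$, and $\mathbf K$ inherits one.

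Taking the product of the Galois conjugates of a polynomial defines
$$\mathrm{Nm}:\bigoplus_{j=1}^{n'}H^0(B',\rho^*D^j)\to\bigoplus_{j=1}^nH^0(B,D^j).$$
This map is finite, since it is homogeneous and $\mathrm{Nm}^{-1}(0)=\{0\}$. Put $\mathcal A'=\mathrm{Nm}^{-1}(\mathcal A)$. A point of $\mathcal A'$ gives an integral spectral curve $C'\to B'$ and a finite birational map $\nu:C'\to C$. The integer $r_0=p_a(C)-p_a(C')$ is constant on $\mathcal A'$.

Let $f':\overline J{}'\to\mathcal A'$ be the compactified Jacobian of $C'$. Restriction to the divisors $No_i$ gives $\mathrm{ev}':\overline J{}'\to\mathcal M$. For a test sheaf $\mathcal F$, define two complexes on $\mathcal A'$:
$$\mathcal K(\mathcal F)=\mathrm{Nm}^*f_*(\mathcal L\otimes\mathrm{ev}^*\mathcal F),\qquad \mathcal K'(\mathcal F)=f'_*\,\mathrm{ev}'^*\,\mathrm{CT}\,\mathcal F\,[-2r_0](-r_0).$$

**Proposition 2.1.** *If $\mathcal F$ is pure of weight $w$ over $\mathbb F_q$, so are $\mathcal K(\mathcal F)$ and $\mathcal K'(\mathcal F)$.*

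*Proof.* We first show that $\mathrm{ev}$ is smooth. Put $\mathcal V=\pi_*\mathcal N$. The obstruction to extending a deformation of $(\mathcal V,x)|_{No}$ lies in $\mathbb H^2$ of the complex
$$\operatorname{ad}x:\mathcal End(\mathcal V)(-No)\to\mathcal End(\mathcal V)\otimes D(-No).$$
By Serre duality this group is dual to $\operatorname{Hom}_C(\mathcal N,\mathcal N\otimes\pi^*D^{-1}(No))$. That space vanishes because $C$ is integral and $\deg D>N$. The same argument applies to $\mathrm{ev}'$.

Up to the operation $[2d](d)$, the functor $\mathrm{CT}$ is hyperbolic localization on $\mathfrak g_N$ for a cocharacter of the center of $M$. It preserves purity and weight by Braden's theorem [19]. Proper direct images do so too [18]. Thus $\mathcal K'(\mathcal F)$ and $f_*(\mathcal L\otimes\mathrm{ev}^*\mathcal F)$ are pure of weight $w$.

Next, $\mathbf K$ is supported over $\mathrm{Nm}(\mathcal A')$. For $a\in\mathcal A(k)$, let $J$ be the connected group of degree zero line bundles on $C$ trivialized on $\pi^{-1}(No)$. It acts on $\overline J_a$ over $\mathcal G$, and
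$$\delta(\alpha\otimes\mathcal N)=\mathrm N_{C/B}(\alpha)\otimes\delta(\mathcal N).\tag{1}$$
Hence $\mathrm N_{C/B}^*\widetilde{\mathcal E}\boxtimes\mathbf K_a\cong\overline{\mathbb Q}_\ell\boxtimes\mathbf K_a$ on $J\times\mathcal G$. If $\mathbf K_a\neq0$, then $\mathrm N_{C/B}^*\widetilde{\mathcal E}$ is trivial on $J$. Pulling back by an Abel–Jacobi map shows that $\pi^*\mathcal E$ is generically trivial. So $k(B')$ embeds in $k(C)$ over $k(B)$. The minimal polynomial of $x$ over $k(B')$ is then a point of $\mathcal A'$ above $a$.

Finally, the polynomials in $\mathcal A$ are irreducible and separable. So $\operatorname{Gal}(B'/B)$ acts simply transitively on each nonempty geometric fiber of $\mathcal A'\to\mathcal A$. This map is therefore an étale cover followed by a universal homeomorphism onto a closed subset containing the support of $f_*(\mathcal L\otimes\mathrm{ev}^*\mathcal F)$. The pullback of this complex is thus pure of weight $w$. $\square$

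For $s\ge N$, put
$$V_s=H^0\big(B',\rho^*(D(-so-\infty))\big),\qquad V=V_N.$$
The vector group $V$ acts on $\mathcal A'$ by translating $C'$ along the fibers of $\rho^*D$. This changes neither the abstract cover $C'\to B'$ nor its equation over $No+\infty$. The action therefore lifts to $\overline J{}'$ over $\mathcal M$, and **$\mathcal K'(\mathcal F)$ is $V$-equivariant**.

Call $a\in\mathcal A'(k)$ *nodal* if, away from the fiber over $o$, the map $\nu$ is an isomorphism except at points where it glues two smooth points of $C'$ into an ordinary double point. This condition is constructible.

**Lemma 2.2.** *Suppose $\deg D\ge s+6$. For every $a\in\mathcal A'(k)$, the point $a+z$ is nodal for all $z$ in a dense open subset of $V_s$.*

*Proof.* Nothing needs to be checked over $\infty$. The map $\nu$ is unramified, so it is an isomorphism wherever it is injective. Two distinct points $c_1,c_2\in C'$ over $v\ne o,\infty$ have the same image after translation exactly when they lie over distinct points $v_1',v_2'$ of $B'$ and
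$$x(c_1)+z(v_1')=x(c_2)+z(v_2').$$

By Riemann–Roch, $V_s$ surjects onto the sections over any subscheme of length at most $4$ away from $\rho^{-1}\{o,\infty\}$. The map $C'\to B'$ fails to be étale at $c_1$ or $c_2$ for only finitely many pairs, and a general $z$ glues none of them. For the other pairs, tangency imposes two independent affine conditions on $z$, and the pairs vary in dimension one. Gluing three points also imposes two conditions on a one-dimensional family. A general $z$ avoids both. $\square$

In particular, the nodal points contain a dense open subset of every $V$-stable closed subset of $\mathcal A'$.

## 3. A product formula

For $a\in\mathcal A'(k)$, the equations of $C'$ at the points $o_i$ are polynomials $P_i$ as in Section 1. Let $\gamma(a)$ be the corresponding regular element. Let $\widetilde C$ be the normalization of $C'$, and put
$$W=H^\bullet(\operatorname{Jac}\widetilde C)\otimes\bigotimes_{c}H^\bullet(Z_c).$$
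Here $c$ runs over the singular points of $C'$ not above $o$, and $Z_c$ is defined like $Z_\gamma$ from the completed local ring at $c$. The graded space $W$ is unchanged by translation, and $W^0=\overline{\mathbb Q}_\ell$.

We write $\mathbf K_a$ for $\mathbf K_{\mathrm{Nm}(a)}$. The next proposition adds a level to the product formulas of [15] and [4].

**Proposition 3.1.** *If $a$ is nodal, then*
$$\mathbf K_a[2r_0](r_0)\cong K_{\gamma(a)}\otimes W,\qquad (\mathrm{ev}'|\overline J{}'_a)_!\overline{\mathbb Q}_\ell\cong\varepsilon_{M!}\overline{\mathbb Q}_\ell\otimes W .$$
*In the unitary case, for $a\in\mathcal A'(\mathbb F_q)$, the first isomorphism commutes with $\sigma$.*

We use the following *homotopy principle*. If a connected group $H$ acts on a variety over $\mathcal G$, it acts trivially on the $!$-direct image $K$ of any equivariant sheaf. Indeed, the action is an endomorphism of $\overline{\mathbb Q}_\ell\boxtimes K$ on $H\times\mathcal G$. By the Künneth formula, its restriction to $\{h\}\times\mathcal G$ does not depend on $h$.

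*Proof.* Let $c$ run over the singular points of $C$ not above $o$, together with one index $o$ for the whole fiber over $o$. Let $R_c$ be the completed semilocal ring and $\widetilde R_c$ its normalization. Define $X_c,\Lambda_c,Z_c$ as in Section 1. Put $U_c=R_c^\times$ for $c\neq o$, and $U_o=R_o^\times\cap(1+t^NR_o)$.

The group $J$ is an extension of $\operatorname{Jac}\widetilde C$ by the connected affine group
$$Q=\Big(\prod_c\widetilde R_c^\times/U_c\Big)\Big/k^\times .$$
Over $k$ such an extension has finite order. So $J=AQ$, where $A$ is the maximal abelian subvariety of $J$, and $A$ is isogenous to $\operatorname{Jac}\widetilde C$.

Let $X\subset\prod X_c$ and $\Lambda^0\subset\prod\Lambda_c$ be the parts of total index zero, indices being taken relative to the $R_c$. Gluing local lattices to $\mathcal O_C$ gives a homomorphism $Q\times\Lambda^0\to J$ and a morphism
$$\mu:A\times X\to\overline J_a,\qquad(\alpha,L)\mapsto\alpha\otimes L .$$
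Every rank one torsion-free sheaf is a twist of a glued sheaf by a line bundle. Since $J=AQ$, the map $\mu$ is surjective.

An isomorphism $\alpha\otimes L\cong L'$ trivializes $\alpha$ away from the points $c$. It thus presents $\alpha$ as the image of some $g\in Q\times\Lambda^0$ with $gL=L'$. The fibers of $\mu$ are therefore the orbits of
$$\Gamma=\ker\big(A(k)\times Q(k)\times\Lambda^0\to J(k)\big).$$
This group surjects onto $\Lambda^0$ with finite kernel. As $J(k)$ is a torsion group, $\Lambda'=\ker(\Lambda^0\to J)$ has finite index in $\Lambda^0$. We obtain a finite surjection
$$A\times X/\Lambda'\to\overline J_a$$
whose fibers are the orbits of the finite group $\Gamma/\Lambda'$. Moreover $\mathrm{ev}\circ\mu$ is given by $\varepsilon$ on the factor $X_o$, and the whole group $A\times Q\times\Lambda^0$ acts over $\mathcal G$.

The norm from $C$ to $B$ factors through $\operatorname{Pic}(B')$, on which $\widetilde{\mathcal E}$ is canonically trivial. By (1), $\mu^*\mathcal L$ is then constant on each connected component, with stalk $\bigotimes_c\mathcal E_{\pi(c)}^{\otimes\operatorname{ind}L_c}$. The group $\Gamma$ acts on these stalks through $\Lambda^0$: a uniformizer of a branch lying over $v'\in B'$ acts by $u_{v'}^{-1}$. So $\mu^*\mathcal L$ is the pullback of a local system $\boxtimes\mathcal L_c$ on $\prod Z_c=X/\Lambda^0$.

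Push forward to $\mathcal G$ and take invariants under $\Gamma/\Lambda'$. By the homotopy principle for $A\times Q$, this group acts through $\Lambda^0/\Lambda'$. Hence
$$\mathbf K_a\cong H^\bullet(A)\otimes\varepsilon_!\mathcal L_o\otimes\bigotimes_{c\neq o}H^\bullet(Z_c,\mathcal L_c).$$

Our numbering of the $o_i$ gives $\mathcal L_o=\mathcal L_\kappa$. If $\nu$ is an isomorphism at $c$, all branches at $c$ lie over one point of $B'$, and $\mathcal L_c$ is trivial. There remain $r_0-r(\gamma(a))$ double points, whose two branches lie over distinct points of $B'$. For each of them $Z_c$ is a nodal cubic and $\mathcal L_c$ is nontrivial, so the factor is $\overline{\mathbb Q}_\ell[-2](-1)$. This proves the first formula. The same argument for $C'$, with constant coefficients, proves the second.

In the unitary case every step commutes with $\sigma$, which acts on $J$ by Frobenius followed by inversion. On the product of the nodal cubics, the local system is constant over the dense torus, with trivial $\sigma$-structure at the origin. So $\sigma$ acts on its top cohomology exactly by the indicated Tate twist. $\square$

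## 4. A calculation of traces

Only the ordinary Frobenius $\mathrm{Fr}$ occurs in this section.

**Lemma 4.1.** *Let $\mathcal F$ be defined over $\mathbb F_q$, and let $a\in\mathcal A'(\mathbb F_q)$. The traces of $\mathrm{Fr}$ on $\mathcal K(\mathcal F)_a$ and $\mathcal K'(\mathcal F)_a$ are equal in each of the following cases:*

*(i) $a$ is nodal;*

*(ii) every closed point of $B$ over which $\nu$ is not an isomorphism splits completely in $B'$.*

*The same holds over every finite extension of $\mathbb F_q$.*

*Proof.* We work over $\mathbb F_q$. For a closed point $v\in B$, let $R_v\subset R_v'$ be the completed semilocal rings of $C$ and $C'$ above $v$. Let $E_v$ be their total ring of fractions, and let $\Lambda_v\subset E_v^\times$ be generated by uniformizers. Let $\chi(v)$ be the Frobenius eigenvalue of $\mathcal E$ at $v$. Put
$$S_v=\sum_{L}\chi(v)^{\operatorname{ind}L}\,\phi_v(L),\qquad S'_v=\sum_{L'}\phi'_v(L').$$
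The sums run over $R_v$-stable, respectively $R_v'$-stable, lattices modulo $\Lambda_v$, and the index is measured in $\mathcal O_v$-length. The functions $\phi_o,\phi'_o$ are the trace functions of $\mathcal F$ and $\mathrm{CT}\,\mathcal F$, and $\phi_v=\phi'_v=1$ for $v\ne o$.

Since $\widetilde C$ maps to $B'$, the summands are $E_v^\times$-invariant. The points of $\overline J_a(\mathbb F_q)$ are the degree zero families $(L_v)$ modulo the multiplicative group of the function field of $C$. Put $h=|\operatorname{Jac}\widetilde C(\mathbb F_q)|$. An orbit of the idèle group with stabilizer $\prod U_v$ contains $h\prod[\widetilde R_v^\times:U_v]$ such points, and $[\widetilde R_v^\times:U_v]$ is the number of $\Lambda_v$-orbits in $E_v^\times L_v$. The same holds for $C'$. By the trace formula, the two traces are
$$h\prod_vS_v\qquad\text{and}\qquad q^{r_0}h\prod_vS_v'.$$
Put $r_v=\dim_{\mathbb F_q}R'_v/R_v$. Since $\sum r_v=r_0$, it suffices to show that $S_v=q^{r_v}S_v'$.

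Suppose that $R_v=R'_v$. All lattices are then modules over $\mathcal O_{B'}$, so $\chi(v)^{\operatorname{ind}L}=1$. For $v\ne o$ this gives the equality.

Suppose that $v$ splits completely, as $o$ does. Then $\chi(v)=1$ and $E_v=\bigoplus E_i$. Fix stable lattices $L_i\subset E_i$ and bases of them. The lattices with graded pieces $L_i$ for the standard flag are the $u\cdot\bigoplus L_i$, with $u$ block unipotent and taken modulo integral matrices. In the resulting basis, $x$ has matrix $u^{-1}\gamma u=\gamma+\xi$, where $\gamma$ is its matrix on $\bigoplus L_i$. The map $u\mapsto\xi$ is a bijection onto the strictly block triangular matrices, and its Jacobian has absolute value $q^{-r_v}$. The contribution of $(L_i)$ is therefore $q^{r_v}$ times the average of $\phi_v(\gamma+\xi)$ over integral $\xi$. This equals $q^{r_v}\phi'_v((L_i))$.

It remains to treat $v\neq o$ in case (i). Both sums factor over the closed points of $C$ above $v$, and the factors agree where $\nu$ is an isomorphism. Consider a double point $c$ created by $\nu$, with residue field of cardinality $q_c$. Put $\eta=1$ if its branches are rational and $\eta=-1$ if they are conjugate. The Frobenius at $c$ fixes or exchanges the two distinct vectors $u_{v'}$ attached to the branches, so it acts on $\mathcal E$ by $\eta$.

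Modulo uniformizers, the stable lattices at $c$ are the normalization, which has weight $\eta$, and $q_c-\eta$ invertible lattices, each of weight $1$. The factor for $C$ is thus $q_c$, and the factor for $C'$ is $1$. $\square$

## 5. Local reductions

The complexes on $\mathcal G$ form a Krull–Schmidt category, since idempotents split and Hom spaces are finite-dimensional. So do the complexes $K$ equipped with an isomorphism $\sigma^*K\cong K$.

**Lemma 5.1.** *(a) Let $K,K'$ have $\sigma$-structures. For every sufficiently large prime $m$, a morphism $K\to K'$ commuting with $\sigma^m$ commutes with $\sigma$.*

*(b) Let $W$ be a finite-dimensional graded space in degrees $\ge0$, with $W^0=\overline{\mathbb Q}_\ell$. If $K\otimes W\cong K'\otimes W$, then $K\cong K'$. The same holds with $\sigma$-structures, if $\sigma$ acts trivially on $W^0$.*

*Proof.* (a) Let $\theta$ be the automorphism induced by $\sigma$ on $\operatorname{Hom}(K,K')$. For large primes $m$, no primitive $m$-th root of unity is an eigenvalue of $\theta$. Then $1+\theta+\dots+\theta^{m-1}$ is invertible, so $\ker(\theta^m-1)=\ker(\theta-1)$.

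(b) For an indecomposable object $I$, let $d(I)$ be the lowest degree of a nonzero cohomology sheaf. Then $I\otimes W$ is the sum of $I$ and of indecomposables with larger $d$. Suppose some $I$ has different multiplicities in $K$ and $K'$, and choose one with $d(I)$ minimal. Its multiplicities in $K\otimes W$ and $K'\otimes W$ also differ. $\square$

By (a), in proving the unitary assertion of Theorem 1.2 we may repeatedly replace $q$ by $q^m$, for large odd primes $m$.

**Lemma 5.2.** *Given a regular $\gamma$, there is an integer $s$ such that changing the $P_i$ modulo $t^s$ changes none of $r$, $Z_\gamma$, $\mathcal L_\kappa$, $\varepsilon$, $\varepsilon_M$. In the unitary case, a rational change also preserves the $\sigma$-structure of $K_\gamma$.*

*Proof.* By Hensel's lemma, polynomials close to the separable polynomials $P_i$ have roots $\tilde x_i\in E_i$ with $\tilde x-x\in t^{N+1}R$. Then $\mathcal O[\tilde x]=R$, and $\tilde x$ and $x$ agree on every $L/t^NL$. The identification of $R$ with its $\mathcal O$-dual may change by a unit of $R$. By the homotopy principle this does not affect $K_\gamma$ or its $\sigma$-structure. $\square$

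**Lemma 5.3.** *It suffices to prove Theorems 1.1 and 1.2 when the $\kappa_i$ are all the $e$-th roots of unity and the $n_i$ are equal.*

*Proof.* Choose $e\ge2$ with $\kappa_i^e=1$ for all $i$. Add empty blocks for the missing roots, with $z_i=0$. Enlarge all blocks to a common size by adding general diagonal entries $c_j\in k$; in the unitary case, take them in $\mathbb F_q$ after enlarging $q$. Call the result $\gamma^+$. The objects $r$, $Z_\gamma$ and $\mathcal L_\kappa$ are unchanged, both for $\gamma$ and for $\gamma+z$. This settles the case $N=0$.

Let $N\ge1$. Let $\mathcal S\subset\mathcal G^+$ be the locally closed substack where each $c_j$ is a root of the characteristic polynomial and is a simple root modulo $t$. An object of $\mathcal S$ is canonically the sum of eigenlines for the $c_j$ and a summand of rank $n$. Keeping this summand gives a smooth morphism $\tau:\mathcal S\to\mathcal G$.

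For both $\gamma^+$ and $\gamma^++z$, the map $\varepsilon^+$ factors through $\mathcal S$, and $\tau\circ\varepsilon^+=\varepsilon$. Thus $K_\gamma=\tau_!(K_{\gamma^+}|_{\mathcal S})$, and likewise for $\gamma+z$. This gives the reduction for Theorem 1.2.

For Theorem 1.1 we may assume that $\mathcal F$ is perverse, by the decomposition theorem. Intermediate extension gives a pure complex $\mathcal F^+$ on $\mathcal G^+$ restricting to $\tau^*\mathcal F$. The canonical splitting is given by polynomials in the operator, so it respects invariant flags. It therefore identifies the relevant fibers of $\mathcal P^+\to\mathcal M^+$ and $\mathcal P\to\mathcal M$, in families. Hence $\varepsilon_M^{+*}\,\mathrm{CT}\,\mathcal F^+\cong\varepsilon_M^*\,\mathrm{CT}\,\mathcal F$. $\square$

**Lemma 5.4.** *In the situation of Lemma 5.3, let $\gamma$, $z$ and $s\ge N$ be given. For $\deg D$ large, and after enlarging $q$, there are $a\in\mathcal A'(\mathbb F_q)$ and $\tilde z\in V(\mathbb F_q)$ with the following properties. The points $a$ and $a+\tilde z$ are nodal, and at each $o_i$ we have $a\equiv P_i$ and $\tilde z\equiv z_i$ modulo $t^s$.*

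*Proof.* Riemann–Roch provides $\tilde z$. Let $T$ be the affine space of polynomials with the prescribed jets at the $o_i$. Over $k$ we may also prescribe $n$ distinct roots over $\infty$, and require the polynomial to be Eisenstein at one further point. So $T\cap\mathcal A'$ is a nonempty open subset of $T$. It is $V_s$-stable. By Lemma 2.2, the $a$ for which $a$ and $a+\tilde z$ are nodal contain a dense open subset of $T$. Such a subset has points over $\mathbb F_{q^m}$ for all large $m$. $\square$

## 6. The case of a pure sheaf

**Proposition 6.1.** *Let $\mathcal F$ be pure over $\mathbb F_q$. For every $i$, the perverse sheaves ${}^p\mathcal H^i\mathcal K(\mathcal F)$ and ${}^p\mathcal H^i\mathcal K'(\mathcal F)$ have the same semisimplification. Over $k$, we have $\mathcal K(\mathcal F)\cong\mathcal K'(\mathcal F)$.*

*Proof.* By Proposition 2.1 both complexes are pure of the same weight $w$. A simple constituent of ${}^p\mathcal H^i$ has weight $w+i$, so it determines $i$. Cancel the constituents common to the two complexes. Let $\mathcal D$ and $\mathcal D'$ be the direct sums of those that remain, each placed in its degree. Under either hypothesis of Lemma 4.1, $\mathcal D$ and $\mathcal D'$ have equal traces.

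Suppose they are not both zero, and let $T$ be maximal among the supports of their constituents. Choose a smooth dense open subset $T^\circ\subset T$ that misses the other supports and on which all constituents are shifted local systems.

Suppose first that $T$ is the support of a constituent of $\mathcal D'$. Since $\mathcal K'(\mathcal F)$ is equivariant under the connected group $V$, the set $T$ is $V$-stable. By Lemma 2.2 we may assume that all points of $T^\circ$ are nodal. Lemma 4.1(i) and the Chebotarev theorem then show that $\mathcal D$ and $\mathcal D'$ have the same class in the Grothendieck group of local systems on $T^\circ$. This is impossible: they have no common constituent, and weights prevent cancellation within either of them.

Otherwise $\mathcal D'$ vanishes on $T^\circ$ and $\mathcal D$ does not. Take $a\in T^\circ(k)$. Hypothesis (ii) of Lemma 4.1 holds at $a$ over $\mathbb F_{q^m}$ for all sufficiently divisible $m$. For all these $m$,
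$$\operatorname{Tr}(\mathrm{Fr}^m,\mathcal D_a)=0.$$
But $H^j(\mathcal D_a)$ is pure of weight $w+j$, because $\mathcal D$ is lisse on $T^\circ$. Eigenvalues in different degrees cannot cancel, so $\mathcal D_a=0$. This is again a contradiction.

Thus $\mathcal D=\mathcal D'=0$. Over $k$, a pure complex is the direct sum of its shifted simple perverse constituents ([18], 5.3.8 and 5.4.5). This gives the last assertion. $\square$

*Proof of Theorem 1.1.* By Section 5 we may assume that $\gamma=\gamma(a)$ with $a$ nodal and rational. Take stalks at $a$ in Proposition 6.1 and apply Proposition 3.1. This gives
$$H^\kappa(\gamma,\mathcal F)\otimes W\;\cong\;R\Gamma\Big(\prod_iZ_{\gamma_i},\varepsilon_M^*\,\mathrm{CT}\,\mathcal F\Big)\otimes W .$$
The perverse and Jordan–Hölder filtrations split over $k$, so the two sides also have the same Frobenius eigenvalues in each degree. Since $W^0=\overline{\mathbb Q}_\ell$, we may cancel $W$ by induction on the degree. $\square$

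## 7. The general case

The isomorphism of Proposition 6.1 need not survive extensions of test sheaves, as Remark 1.4 shows. Constancy along the orbits of $V$ does survive.

**Proposition 7.1.** *Let $a\in\mathcal A'(k)$. Let $\mathbf K_V$ be the pullback of $\mathbf K$ to $V\times\mathcal G$ by $z\mapsto\mathrm{Nm}(a+z)$, and let $\mathrm{pr}:V\times\mathcal G\to\mathcal G$ be the projection. Then the adjunction morphism*
$$\mathbf K_V\to\mathrm{pr}^!\,\mathrm{pr}_!\,\mathbf K_V$$
*is an isomorphism.*

*Proof.* Since $\mathrm{pr}$ is smooth, this morphism commutes with base change. It suffices to check it over each point $y:\operatorname{Spec}k\to\mathcal G$. By the projection formula,
$$\mathbf K_V|_{V\times\{y\}}=\mathcal K(y_!\overline{\mathbb Q}_\ell)|_{a+V}.$$

As $V$ is an affine space, the adjunction morphism of a complex on $V$ is an isomorphism exactly when the complex is constant. Such complexes therefore form a triangulated subcategory. If $\mathcal F$ is pure, then $\mathcal K(\mathcal F)|_{a+V}$ is constant, by Proposition 6.1 and the equivariance of $\mathcal K'(\mathcal F)$. The complex $y_!\overline{\mathbb Q}_\ell$ is mixed, hence a successive extension of shifted pure perverse sheaves. The functor $\mathcal K$ is exact, and the result follows. $\square$

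*Proof of Theorem 1.2.* Apply Lemma 5.3. Choose $s$ as in Lemma 5.2 for both $\gamma$ and $\gamma+z$, and then choose $a$ and $\tilde z$ as in Lemma 5.4. By Proposition 7.1, $\mathbf K_V$ is canonically a pullback from $\mathcal G$. Therefore
$$\mathbf K_a\cong\mathbf K_{a+\tilde z}.$$
In the unitary case this isomorphism commutes with $\sigma$, since the adjunction morphism does and the two points are rational. Proposition 3.1 turns it into
$$K_\gamma\otimes W\cong K_{\gamma+z}\otimes W,$$
with the same $W$ on both sides. Lemma 5.1 concludes the proof. $\square$

*Proof of Theorem 1.3.* Let $\gamma\in\mathfrak m(F)$ have integral characteristic polynomials; we do not yet assume that it is regular. There are $n_1n_2$ differences between an eigenvalue of $\gamma_1$ and an eigenvalue of $\gamma_2$. So some integer $j\in[N,N+n_1n_2]$ is the valuation of none of them. For this $j$,
$$r(\gamma+t^j\mathrm p)\le n_1n_2\,j\le c .$$
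Let $j(\gamma)$ be the least $j$ in this interval with $r(\gamma+t^j\mathrm p)\le c$, and put
$$\gamma^\sharp=\gamma+t^{j(\gamma)}\mathrm p,\qquad r^\sharp=r(\gamma^\sharp).$$
The integers $j(\gamma)$ and $r^\sharp$ depend only on $P_1,P_2$ modulo $t^{c+1}$.

Divide the set of $(L,\gamma)\in Y\times\mathfrak m(F)$ with integral characteristic polynomials and $\gamma^\sharp L\subset L$ into the finitely many pieces where $j(\gamma)$ and $r^\sharp$ are constant. On each piece, pull back $\mathcal F[2r^\sharp](r^\sharp)$ by the $M(F)$-invariant map
$$(L,\gamma)\mapsto(L/t^NL,\ \gamma^\sharp).$$
Define $\mathcal F^H$ as the sum of the extensions by zero of these complexes, with the equivariant structure twisted by the character $\prod\kappa_i^{\operatorname{val}\det m_i}$ of $M(F)$.

Fix $L$ and put $\mathfrak m_L=\mathfrak m(F)\cap\operatorname{End}(L)$. The restriction of $\mathcal F^H$ to $\{L\}\times\mathfrak m(F)$ is supported on $t^{-c}\mathfrak m_L$. On its support, $\gamma_i$ preserves $L\cap F^{n_i}$. So translation by $t^{c+1}\mathfrak m_L$ changes neither the $P_i$ modulo $t^{c+1}$ nor the operator on $L/t^NL$. Thus $\mathcal F^H$ is a test sheaf for $M$.

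Now let $\gamma$ be regular. Then $\gamma^\sharp$ is regular. The resultant of two polynomials lies in the ideal they generate, so $t^c\mathrm p\in\mathcal O[\gamma^\sharp]$. Hence $X_{\gamma^\sharp}\subset Y$, and Theorem 1.2 gives
$$H^{\rm st}(\gamma,\mathcal F^H)=H^\kappa(\gamma^\sharp,\mathcal F)\cong H^\kappa(\gamma,\mathcal F).$$

Finally, let $\kappa=(1,-1)$ and let $\gamma$ be Hermitian. We compare the two definitions of $\sigma$, using the notation of Section 1 for $\gamma^\sharp$. A cyclic vector identifies $F^n$ with $E$, and identifies $L\mapsto\mathrm{Fr}(L)^\vee$ with $L\mapsto h^{-1}(R:\mathrm{Fr}L)$ for some $h\in E^\times$. Multiplying the vector by a unit $u$ multiplies $h$ by $u\,\mathrm{Fr}(u)$. By Lang's theorem we may assume that $h\in\Lambda$. The two definitions of $\sigma$ then agree on $Z_{\gamma^\sharp}$, and the two $\sigma$-structures on $\mathcal L_\kappa$ differ by $\kappa(h)$.

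Put $R_i=\mathcal O[x]/(P_i)$. For a split lattice,
$$(R:L_1\oplus L_2)=P_2(x)\,(R_1:L_1)\oplus P_1(x)\,(R_2:L_2).$$
Apply this to the self-dual lattice $\mathcal O^{n_1}\oplus\mathcal O^{n_2}$ and compare indices in the second summand. We find $\kappa(h)=(-1)^{r^\sharp}$. We therefore give $\mathcal F^H$ the $\sigma$-structure induced by that of $\mathcal F$, multiplied by $(-1)^{r^\sharp}$ on each piece. With this structure, the isomorphism commutes with $\sigma$. $\square$

---

[1] G. Laumon, *Sur le lemme fondamental pour les groupes unitaires*, arXiv preprint, December 2002.

[2] M. Goresky, R. Kottwitz, R. MacPherson, *Homology of affine Springer fibers in the unramified case*, Duke Math. J. **121** (2004), 509–561.

[3] G. Laumon, B. C. Ngô, *Le lemme fondamental pour les groupes unitaires*, Ann. of Math. **168** (2008), 477–573.

[4] B. C. Ngô, *Le lemme fondamental pour les algèbres de Lie*, Publ. Math. IHÉS **111** (2010), 1–169.

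[5] J.-L. Waldspurger, *Le lemme fondamental implique le transfert*, Compositio Math. **105** (1997), 153–236.

[6] J. Xiao, *Endoscopic transfer for unitary Lie algebras*, arXiv:1802.07624.

[7] J. Gordon, T. Hales, *Endoscopic transfer of orbital integrals in large residual characteristic*, Amer. J. Math. **138** (2016).

[8] S. Bartling, K. Ito, *Close fields, affine Springer fibers and fundamental lemmas*, arXiv:2603.18574.

[9] Z. Chen, *A decomposition theorem for the affine Springer fibers*, arXiv:2404.08225.

[10] R. Bezrukavnikov, C. Chan, *Generic character sheaves on parahoric subgroups*, arXiv:2401.07189.

[11] B. C. Ngô, Z. Yun, *Character sheaves on loop Lie algebras: polar partition*, arXiv:2506.14584.

[12] G. Laumon, M. Rapoport, *A geometric approach to the fundamental lemma for unitary groups*, arXiv:alg-geom/9711021.

[13] D. Maulik, J. Shen, *Endoscopic decompositions and the Hausel–Thaddeus conjecture*, arXiv:2008.08520.

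[14] L. Migliorini, V. Shende, *A support theorem for Hilbert schemes of planar curves*, J. Eur. Math. Soc. **15** (2013), 2353–2367.

[15] G. Laumon, *Fibres de Springer et jacobiennes compactifiées*, arXiv:math/0204109.

[16] D. Kazhdan, G. Lusztig, *Fixed point varieties on affine flag manifolds*, Israel J. Math. **62** (1988), 129–168.

[17] A. Altman, S. Kleiman, *Compactifying the Picard scheme*, Adv. Math. **35** (1980), 50–112.

[18] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque **100** (1982).

[19] T. Braden, *Hyperbolic localization of intersection cohomology*, Transform. Groups **8** (2003), 209–216.
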